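\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\dgg}{\mathscr{D}_G(G)}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pl}{Pl}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{question}{Question}
\newtheorem{mainthm}{Theorem}
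\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Examples}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Generic vanishing on affine algebraic groups]{Generic vanishing holds on every \\ connected affine algebraic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Work of Katz--Laumon, Gabber--Loeser, Kr\"amer--Weissauer, Katz and Forey--Fres\'an--Kowalski gives a generic vanishing theorem and a Sato--Tate law for perverse sheaves on commutative algebraic groups over finite fields. In this paper, we prove both for conjugation-equivariant perverse sheaves on an arbitrary connected affine algebraic group. Irreducible characters are weighted by Plancherel measure, and the estimates are uniform in the characteristic. Along the way, we show that these sheaves, modulo negligible ones, form a rigid braided abelian category under convolution. For easy groups, the pure ones form a Tannakian category, and the limit law comes from a compact Lie group.
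\end{abstract}

\maketitle

\section*{Introduction}

Character sheaves are meant to give a geometric form of Fourier analysis on the finite groups $G(\F_Q)$, for $G$ an algebraic group. Lusztig raised the problem beyond reductive groups in \cite{Lus}, and Boyarchenko and Drinfeld developed the unipotent case \cite{BD06,BD14,Boy10}. Lipman recently showed that a unipotent group over $\overline{\F}_q$ with trivial $\mathbb{L}$-packets is easy \cite{Lip}, using Deshpande's comparison of twists with the Asai operator \cite{Des}.

These works concern the sheaves that play the role of characters. Fourier analysis should also describe how an \emph{arbitrary} sheaf decomposes. A conjugation-equivariant complex $K$ on $G$ has a trace function $t_K$, which acts on the irreducible representation $\chi$ of $G(\F_Q)$ by the scalar
$$\widehat K(\chi)=\frac{1}{\chi(1)}\sum_{g\in G(\F_Q)}t_K(g)\chi(g).$$
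For commutative $G$, these sums are governed by generic vanishing theorems. They are due to Katz and Laumon for vector groups \cite{KL}, Gabber and Loeser for tori \cite{GL}, and Kr\"amer and Weissauer for complex abelian varieties \cite{KW}. Katz found the resulting Sato--Tate law for $\mathbb{G}_m$ \cite{Kat12}. Forey, Fres\'an and Kowalski treated all connected commutative groups \cite{FFK}; see also \cite{Zur}. Our goal is to answer the following:

\begin{question}
If $G$ is not commutative and $K$ is perverse, is there square-root cancellation in $\widehat K(\chi)$ for almost all $\chi$, and how are these numbers distributed?
\end{question}

Let $G$ be any connected affine algebraic group over $\F_q$ and let $Q=q^n$. Let $\EE_\chi$ be the local system attached to $\chi$ by the Lang covering, and let $\Pl$ be Plancherel measure.

\begin{mainthm}[\ref{vanishing}]
Let $K$ be a conjugation-equivariant perverse sheaf on $G$. There is a constant $C$ such that, for all $n$ and all $i\ge1$:
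\begin{itemize}
\item[(a)] $\dim H^*_c(G,K\otimes\EE_\chi)\le C\chi(1)$ for every $\chi$;
\item[(b)] $H^i_c(G,K\otimes\EE_\chi)=0$ outside a set of measure $CQ^{-i}$;
\item[(c)] $H^*_c(G,K\otimes\EE_\chi)\to H^*(G,K\otimes\EE_\chi)$ is an isomorphism outside a set of measure $CQ^{-1}$;
\item[(d)] if $K$ has weights $\le0$, then $|\widehat K(\chi)|\le CQ^{(i-1)/2}$ outside a set of measure $CQ^{-i}$.
\end{itemize}
\end{mainthm}

The constant depends only on the complexity of $K$ in the sense of \cite{QST} and on the size of some formulas describing $G$. It does not depend on the characteristic. To our knowledge, this uniformity is new already for tori of dimension at least two.

\begin{mainthm}[\ref{category}, \ref{law}]
Equivariant perverse sheaves on $G$, modulo negligible ones, form a rigid braided abelian category under convolution. If $K$ is pure of weight $0$, then the distributions of $\widehat K$ converge, on average over $n$, to a compactly supported measure $\mu_K$ on $\C$. Its moment of order $(a,b)$ is the multiplicity of the unit object in $K^{\otimes a}\otimes (K^\vee)^{\otimes b}$.
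\end{mainthm}

\begin{mainthm}[\ref{easy}]
If $G$ is easy, then the objects of this category that are pure of weight $0$ form a Tannakian category. Each $\mu_K$ is then the distribution of the trace of a representation of a compact Lie group under Haar measure.
\end{mainthm}

The proofs use no classification of characters or character sheaves. They rely on two facts about the Lang covering. First, it is cut out by the graph of Frobenius, so its linear sections have few Betti numbers compared with its degree. Second, its wild ramification is bounded independently of $Q$. Twists and the Asai operator then convert cohomology into Fourier coefficients. We do not treat non-affine groups.

\section{Preliminaries}

\subsection*{Notation}
Let $k=\overline{\F}_q$ have characteristic $p$, and let $G$ be a smooth connected affine group over $\F_q$ of dimension $d$. We fix an isomorphism $\qlb\cong\C$ and use it to define weights. For $n\ge1$, put $Q=q^n$, let $F$ be the $Q$-Frobenius, and put $\Gamma=G^F$. We have $|\Gamma|\ge(Q-1)^d$. The dependence on $n$ is usually suppressed.

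We identify a representation of $\Gamma$ with its character, write $\Reg$ for the regular representation, and set $\Pl(\chi)=\chi(1)^2/|\Gamma|$ for irreducible $\chi$. Cohomology is taken over an algebraically closed field. We write $h^i_c=\dim H^i_c$ and $b(X,A)=\sum_i h^i_c(X,A)$. Traces on complexes are alternating traces. Inversion on $G$ is $\iota$, and $\LL_\psi$ is a nontrivial Artin--Schreier sheaf.

\subsection{Easy algebraic groups}

\begin{definition}[\cite{BD06}]
The group $G$ is \emph{easy} if $g\in Z(g)^\circ$ for all $g\in G(k)$, where $Z(g)$ is the centralizer of $g$.
\end{definition}

\begin{example}
Connected commutative groups are easy. So are the groups $R^\times$ and $1+\operatorname{rad}R$, for $R$ a finite-dimensional algebra, since their centralizers are open in affine spaces. This includes $\mathrm{GL}_N$, $\mathrm{GL}_N(k[\epsilon]/\epsilon^r)$ and the unitriangular group $\mathrm{UL}_N$.
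\end{example}

\subsection{Convolution and twists}
Let $\dgg$ be the bounded constructible derived category of $G$, equivariant for conjugation. We work either over $k$, or with mixed complexes over $\F_q$. If $m$ is multiplication, put
$$K*K'=m_!(K\boxtimes K'),\qquad K\star K'=m_*(K\boxtimes K'),\qquad K^\vee=\iota^*\DD K.$$
The unit object is the skyscraper sheaf $\delta$ at $1$. We use the following standard facts; see \cite{BD13}. There is an adjunction
\begin{equation}\label{adj}
\Hom(X*K,Y)\cong\Hom(X,Y\star K^\vee),
\end{equation}
and the resulting map $Y*K^\vee\to Y\star K^\vee$ is the one that forgets supports. The automorphism $(a,b)\mapsto(b,b^{-1}ab)$ of $G\times G$ defines a braiding $\beta$ for $*$. The identity functor has an automorphism $\theta$, the \emph{twist}, given on the stalk at $g$ by the action of $g^{\pm1}\in Z(g)$, the sign being a matter of convention. It satisfies
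\begin{equation}\label{balance}
\theta_{K*K'}=\beta_{K',K}\,\beta_{K,K'}\,(\theta_K*\theta_{K'}).
\end{equation}

\subsection{Lang local systems}
The Lang map $L(x)=x^{-1}F(x)$ is a $\Gamma$-torsor over $G$. A representation $V$ of $\Gamma$ therefore gives a local system $\EE_V$, and
$$L_*\qlb=\EE_{\Reg}=\bigoplus_\chi\EE_\chi^{\oplus\chi(1)}.$$
Twisted conjugation $g\mapsto h^{-1}gF(h)$ is transitive, and the stabilizer of $1$ is $\Gamma$. Hence every complex equivariant for this action is a direct sum of shifts of sheaves $\EE_V$. It is determined by its stalk at $1$.

For $K\in\dgg$, put $H^i(K,V)=H^i_c(G,K\otimes\EE_V)$. Conjugation makes this a representation of $\Gamma$.

\begin{lemma}\label{module}
Let $K,K'\in\dgg$, and let $V,W$ be representations of $\Gamma$.
\begin{itemize}
\item[(a)] $H^r(K*K',V)\cong\bigoplus_{i+j=r}H^j(K',H^i(K,V))$.
\item[(b)] $(H^i(K,V)\otimes W)^\Gamma\cong(H^i(\iota^*K,W)\otimes V)^\Gamma$.
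\end{itemize}
\end{lemma}

\begin{proof}
The complex $\iota^*K*\EE_V$ is equivariant for twisted conjugation, and its stalk at $1$ is $R\Gamma_c(G,K\otimes\EE_V)$. So (a) follows from associativity and $\iota^*(K*K')=\iota^*K'*\iota^*K$.

For (b), let $G$ act diagonally on $G\times G$ by twisted conjugation. Consider the equivariant complex with stalks $K_{ab^{-1}}\otimes(\EE_V)_a\otimes(\EE_W)_b$. Compute its compactly supported cohomology on the quotient stack. The slice $b=1$ gives the left side, and the slice $a=1$ gives the right side.
\end{proof}

\subsection{Complexity}
Let $X\subset\PP^M$ be locally closed. The \emph{complexity} $c(A)$ of a complex $A$ on $X$ is the maximum of $b(X\cap\Lambda,A)$ over the geometric generic linear subspaces $\Lambda$ of each dimension.

\begin{theorem}[{\cite[\S\S5--7]{QST}}]\label{qst}
The implied constants below depend only on the dimensions of the ambient spaces, and on the number and degrees of the polynomials defining the varieties and morphisms.
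\begin{itemize}
\item[(a)] $b(X,A)\le c(A)$ and $c(A\otimes B)\ll c(A)c(B)$.
\item[(b)] Each of $f^*A$, $f_!A$, $f_*A$ and $\DD A$ has complexity $\ll c(A)$.
\item[(c)] The complexities of the composition factors of all the $\pH^i(A)$, counted with multiplicity, have sum $\ll c(A)$.
\item[(d)] Artin--Schreier sheaves on $\A^1$ and Kummer sheaves on $\mathbb{G}_m$ have complexity $\ll1$.
\end{itemize}
\end{theorem}

Fix a closed embedding $G\subset\mathrm{SL}_N\subset\A^{N^2}$ over $\F_q$ and generators for the ideal of $G$. Fix also a maximal torus $T$ defined over $\F_q$, with $T_k\cong\mathbb{G}_m^r$. By the Bruhat decomposition, $G_k$ is a finite disjoint union of cells with isomorphisms
\begin{equation}\label{cells}
g_w:\A^{a_w}\times T\xrightarrow{\ \sim\ }B\dot wB,\qquad g_w(0,t)=\dot wt,\quad \dot w\in N_G(T).
\end{equation}

\begin{definition}
A \emph{constant} is a positive number depending only on $N$, on the number and degrees of these equations and formulas, and on the complexities of the complexes under discussion. The letter $C$ and the symbol $O(\cdot)$ refer to such constants. A property holds for \emph{almost all} $\chi$ if it fails on a set of measure $O(1/Q)$.
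\end{definition}

Constants never depend on $n$. For a group such as $\mathrm{GL}_N$, $\mathrm{UL}_N$ or $\mathbb{G}_m^r$, they do not depend on $q$ either.

\subsection{Sheaf-function correspondence}
For $K$ defined over $\F_q$, let $t_{K,m}$ be its trace function on $G^{F^m}$, and put $t_K=t_{K,1}$. Then $\widehat{K*K'}=\widehat K\,\widehat{K'}$. If $K$ is perverse and pure of weight $0$, then $t_{\DD K}=\overline{t_K}$ by a theorem of Gabber \cite[Lemma 1.8.1]{Kat05}. Hence the Fourier coefficients of $K^\vee$ and $K$ are complex conjugates. By construction,
\begin{equation}\label{langtrace}
t_{\EE_V,m}(y^{-1}F(y))=\Tr(F^m(y)y^{-1}\mid V).
\end{equation}
So the trace function of $\EE_\chi$ on $\Gamma$ is an Asai twist of $\chi$, rather than $\chi$ itself. The twist $\theta$ corrects for this, as in \cite[Proposition 3.4]{Des}.

\begin{lemma}\label{asai}
If $A$ is a simple equivariant perverse sheaf over $\F_q$, there is a root of unity $\zeta_A$ such that
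$$\chi(1)\widehat A(\chi)=\zeta_A\Tr(F\mid H^*(A,\chi))\quad\text{for all }\chi.$$
\end{lemma}

\begin{proof}
The twist $\theta_A$ is a scalar. It is a root of unity because elements of $G(k)$ have finite order. The element $g=y^{-1}F(y)$ lies in $\Gamma$ if and only if $g'=F(y)y^{-1}=ygy^{-1}$ does. Transport by $y$ identifies the stalks at $g$ and $g'$, and changes Frobenius by the action of $g^{\pm1}$. Thus $t_A(g')=\zeta_At_A(g)$, with $\zeta_A=\theta_A^{\pm1}$. Both $y\mapsto g$ and $y\mapsto g'$ are $|\Gamma|$-to-one onto $\Gamma$. Now apply \eqref{langtrace} and the trace formula.
\end{proof}

\section{Main Results}

\subsection{Cohomology of the Lang covering}
Equivariance is not needed in this subsection or the next. For $x\in\A^M$, let $x^{(Q)}$ be its coordinatewise $Q$-th power, and put $\Delta(x)=(x,x^{(Q)})$.

\begin{lemma}\label{graph}
Let $Y\subset\A^M$ be a smooth closed subscheme of pure dimension $e$ over an algebraically closed extension of $k$. Let $\KK$ be a complex on $\A^{2M}$. Then
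$$b(Y,\Delta^*\KK)\ll c(\KK)\,Q^e,$$
with an implied constant depending only on $M$ and the number and degrees of the equations of $Y$.
\end{lemma}

\begin{proof}
First let $Y=\A^e$ and $M=e$. By Theorem \ref{qst}(a), it is enough to show that the constant sheaf on $\Delta(\A^e)$ has complexity at most $Q^e$. A linear section of $\Delta(\A^e)$ is a fibre of an additive map $\A^e\to\A^j$ of degree at most $Q$. With its reduced structure, it is empty or a translate of a subgroup of $\mathbb{G}_a^e$. Hence it is a disjoint union of affine spaces, and B\'ezout's inequality bounds their number by $Q^e$.

In general, Jacobian minors partition $Y$ into boundedly many locally closed pieces $Z$, each with an unramified coordinate projection $\pi:Z\to\A^e$. Let $Z'$ be obtained by raising the coefficients of the equations of $Z$ to the $Q$-th power. Then $\pi$ is unramified on $Z'$, and $\Delta(Z)\subset Z\times Z'$. Put
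$$W=\{(z,z')\in Z\times Z':\pi(z')=\pi(z)^{(Q)}\}.$$
The projection $W\to Z$ is unramified and separated, so the image of its section $\Delta$ is open and closed. Thus $R\Gamma_c(Z,\Delta^*\KK)$ is a direct summand of
$$R\Gamma_c(W,\KK)=R\Gamma_c\bigl(\A^e,\Delta^*(\pi\times\pi)_!(\KK|_{Z\times Z'})\bigr).$$
The first case and Theorem \ref{qst}(b) finish the proof.
\end{proof}

Part (a) of the next lemma is a form of the weak Lefschetz theorem; compare \cite{Kat93}.

\begin{lemma}\label{lefschetz}
Let $P$ be a perverse sheaf on $\A^M$ and $H$ a geometric generic affine hyperplane, so that $P|_H[-1]$ is perverse.
\begin{itemize}
\item[(a)] For $i\ge1$, we have $h^i_c(\A^M,P)\le h_c^{i-1}(H,P|_H[-1])$.
\item[(b)] The cone of $R\Gamma_c(\A^M,P)\to R\Gamma(\A^M,P)$ has cohomology of total dimension at most $3b(H,P)+b(H,\DD P)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\lambda$ be a geometric generic linear form, and let $\mathcal C$ be the cone of $\lambda_!P\to\lambda_*P$. We claim that $\mathcal C$ is constant on $\A^1$. Take Fourier transforms, using the version with supports for the source and the one without supports for the target. Over $\mathbb{G}_m$, the resulting map is the pullback along $t\mapsto t\lambda$ of the map $\mathrm{FT}_!P\to\mathrm{FT}_*P$. Base change applies because $t\mapsto t\lambda$ is a limit of smooth maps. Since $\mathrm{FT}_!\to\mathrm{FT}_*$ is an isomorphism \cite{KL}, the Fourier transform of $\mathcal C$ is supported at $0$. This proves the claim.

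By Artin vanishing, $\lambda_!P\in{}^pD^{\ge0}$ and $\lambda_*P\in{}^pD^{\le0}$. So $\pH^i(\lambda_!P)$ is constant for $i\ge1$, and its $H^0_c$ vanishes. A perverse sheaf on $\A^1$ has only $H^0_c$ and $H^1_c$, and $h^1_c$ is at most its generic rank. Hence $h^i_c(P)$ is at most the generic rank of $\pH^{i-1}(\lambda_!P)$. This is (a).

For (b), factor the map as
$$R\Gamma_c(\A^1,\lambda_!P)\to R\Gamma(\A^1,\lambda_!P)\to R\Gamma(\A^1,\lambda_*P).$$
The first cone is the cohomology of the inertia group at infinity on the generic stalk. Its dimension is at most $2b(H,P)$. The dimension of the second is the total rank of $\mathcal C$. This is at most $b(H,P)+b(H,\DD P)$, because $\lambda_*P=\DD\lambda_!\DD P$.
\end{proof}

\begin{prop}\label{average}
Let $K$ be a perverse sheaf on $G$. Then $H^i_c(G,L^*K)=0$ for $i<0$, and
$$h^i_c(G,L^*K)=O(Q^{d-i})\quad\text{for }i\ge0.$$
The cone of $R\Gamma_c(G,L^*K)\to R\Gamma(G,L^*K)$ has total dimension $O(Q^{d-1})$.
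\end{prop}

\begin{proof}
As $L$ is \'etale, $L^*K$ is perverse with dual $L^*\DD K$. The first assertion is Artin vanishing. We have $L^*K=\Delta^*\KK$, where $\KK$ is the pullback of $K$ under $(x,y)\mapsto x^{-1}y$, extended by zero from $G\times G$. By Bertini's theorem, a generic linear section of $G$ of codimension $i$ is empty or smooth of dimension $d-i$. Apply Lemma \ref{graph} to these sections, and use Lemma \ref{lefschetz}, iterating part (a).
\end{proof}

The same estimate for the cone holds for any complex $K$, by d\'evissage and Theorem \ref{qst}(c).

\subsection{A bound for each representation}
Proposition \ref{average} is an average over $\chi$. We now prove a bound for each $\chi$ separately. The argument twists by a very wild Artin--Schreier sheaf. It is in the spirit of the dilatations of Abbes and Saito \cite{AS} and of the bounds for Betti numbers by conductors of Hu and Teyssier \cite{HT}.

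\begin{prop}\label{uniform}
For every complex $K$ on $G$ and every representation $V$ of $\Gamma$, we have $b(G,K\otimes\EE_V)\le C\dim V$.
\end{prop}

\begin{proof}
By Theorem \ref{qst}, it is enough to prove $c(g_w^*\EE_V)\le C\dim V$ for each cell \eqref{cells}. Let $\overline X\cong\PP^m$ be a generic linear subspace of $\PP^{a_w+r}$, and put $X=\overline X\cap(\A^{a_w}\times T)$. This is the complement of $r+1$ hyperplanes $z_i=0$ in general position. By Artin vanishing and Lemma \ref{lefschetz}(a), it is enough to show, for each $m$, that
\begin{equation}\label{goal}
h^m_c(X,g_w^*\EE_V)\le C\dim V.
\end{equation}
We may assume $m\ge1$.

For $s\in\A^1$, put $g_s(v,t)=g_w(sv,t)$. Choose a positive integer constant $c$ bounding the order of the poles of the entries of $g_s$ and $g_s^{-1}$ along the boundary. Choose $D\in\{4c+1,4c+2\}$ prime to $p$. Let $\phi$ be a form of degree $D(r+1)$ whose zero locus is transverse to all boundary strata, and put $f=\phi/(z_0\cdots z_r)^D$.

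\smallskip
\noindent\emph{Claim.} For $\tau\ne0$, the number $h^m_c(X,g_s^*\EE_V\otimes\LL_\psi(\tau f))$ is independent of $s$.
\smallskip

The claim implies \eqref{goal}, as follows. The restriction of $\EE_V$ to $\dot wT$ is trivialized by the covering $t\mapsto t^{-1}\dot wF(t)$, whose degree is prime to $p$. So $g_0^*\EE_V$ is a sum of $\dim V$ products of Kummer sheaves. By Theorem \ref{qst}, the number in the claim is at most $C\dim V$. Now set $s=1$ and let $\tau$ vary. By Artin vanishing, the complex $\pr_!(g_w^*\EE_V\otimes\LL_\psi(\tau f))[m+1]$ on the $\tau$-line lies in ${}^pD^{\ge0}$. Its cohomology sheaf in degree $-1$ therefore has no sections with finite support. The stalk of this sheaf at $\tau=0$ injects into the generic stalk, which gives \eqref{goal}.

To prove the claim, let $\GG$ be the extension by zero of $g_s^*\EE_V\otimes\LL_\psi(\tau f)$ to $\overline X\times\A^1_s$. By proper base change, it suffices to show that its nearby cycles $\Psi_z$ vanish at each boundary point $z$, over each value $s_0$ of $s$.

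Choose a small affine neighbourhood $U$ of $z$, with linear coordinates $y_1,\dots,y_m$ centred at $z$, in which the boundary has equation $\zeta=y_1\cdots y_j=0$. Write $\tau f=\phi'/\zeta^D$, with $\phi'$ regular. Define $\alpha(y,u)$, for $u\in\A^1$, by changing one coordinate:
\begin{itemize}
\item if $\phi'(z)\ne0$, replace $y_1$ by $y_1(1+u\zeta^D)$;
\item otherwise choose $i>j$ with $\partial_i\phi'(z)\ne0$, and replace $y_i$ by $y_i+u\zeta^D$.
\end{itemize}
Near $\{\zeta=0\}\subset U\times\A^1_u$, this is a smooth map to $U$. It is congruent to the projection $\pr$ modulo $\zeta^D$, and $\alpha^*\zeta/\zeta\equiv1$ modulo $\zeta^D$. The function $\varepsilon=\alpha^*(\tau f)-\tau f$ is regular there. On $\{z\}\times\A^1_u$ it equals $\kappa u$, where $\kappa$ is $-D\phi'(z)$ in the first case and $\partial_i\phi'(z)$ in the second. In both cases $\kappa\neq0$.

Next we show that $\alpha$ does not change the Lang torsor. Let $R$ be the henselization along $\zeta$ of the coordinate ring of $U\times\A^1_u\times\A^1_s$. Consider the points $g=g_s(y)$ and $g'=g_s(\alpha(y,u))$ of $G(R[1/\zeta])$. The matrices $g^{\pm1}$ and $g'^{\pm1}$ lie in $\zeta^{-c}M_N(R)$, and $gg'^{-1}-1\in\zeta^{D-2c}M_N(R)$. We solve
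$$h=gF(h)g'^{-1},\qquad h=1+\zeta^{e}v,\quad e=2c+1.$$
In terms of $v$, the equation is
$$v=\zeta^{-e}(gg'^{-1}-1)+\zeta^{e(Q-1)}\,g\,v^{(Q)}g'^{-1}.$$
The first term on the right lies in $M_N(R)$. The coefficients of the second are divisible by $\zeta$, for every $Q\ge2$. Hensel's lemma gives a solution $v\in M_N(R)$. The matrix $h$ is the $\zeta$-adic limit of the sequence $h_0=1$, $h_{i+1}=gF(h_i)g'^{-1}$, whose terms lie in $G$. Hence $h\in G(R)$. Since $g'=h^{-1}gF(h)$, the map $x\mapsto xh$ is an isomorphism of torsors $L^{-1}(g)\to L^{-1}(g')$.

On an \'etale neighbourhood of $\{\zeta=0\}$, we now have
$$\alpha^*\GG\cong\pr^*\GG\otimes\LL_\psi(\varepsilon).$$
Nearby cycles commute with smooth pullback and with tensoring by a local system. On the line $\{z\}\times\A^1_u\times\{s_0\}$, the constant complex with value $\Psi_z$ is therefore isomorphic to $\Psi_z\otimes\LL_\psi(\kappa u)$. This forces $\Psi_z=0$.
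\end{proof}

\subsection{Generic vanishing}
From now on, all complexes are equivariant.

\begin{lemma}\label{ratio}
Every irreducible constituent of $H^*(K,\chi)$ has dimension at least $\chi(1)/C$. Moreover, $H^*(K,\Reg)$ embeds in a sum of $O(1)$ copies of $\Reg$.
\end{lemma}

\begin{proof}
If $\sigma$ occurs in $H^*(K,\chi)$, then $\chi^*$ occurs in $H^*(\iota^*K,\sigma^*)$ by Lemma \ref{module}(b). Proposition \ref{uniform} gives $\chi(1)\le C\sigma(1)$. Similarly, the multiplicity of $\sigma$ in $H^*(K,\Reg)$ is $\dim H^*(\iota^*K,\sigma^*)\le C\sigma(1)$.
\end{proof}

\begin{theorem}\label{vanishing}
Let $K\in\dgg$ be perverse, and let $i\ge1$.
\begin{itemize}
\item[(a)] $\dim H^*(K,\chi)\le C\chi(1)$ for all $\chi$.
\item[(b)] $\Pl\{\chi:H^i(K,\chi)\ne0\}\le CQ^{-i}$.
\item[(c)] For almost all $\chi$, the map $H^*_c(G,K\otimes\EE_\chi)\to H^*(G,K\otimes\EE_\chi)$ is an isomorphism, and both sides are concentrated in degree $0$.
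\item[(d)] If $K$ is defined over $\F_q$ and has weights $\le0$, then
$$\Pl\{\chi:|\widehat K(\chi)|>CQ^{(i-1)/2}\}\le CQ^{-i}.$$
\end{itemize}
\end{theorem}

\begin{proof}
Part (a) is Proposition \ref{uniform}. By Proposition \ref{average},
$$\sum_\chi\chi(1)\dim H^i(K,\chi)=O(Q^{d-i}).$$
Each nonzero term is at least $\chi(1)^2/C$, by Lemma \ref{ratio}. Dividing by $|\Gamma|$ gives (b).

The map in (c) is $\Gamma$-equivariant, and its target is dual to $H^*(\DD K,\chi^*)$. So its kernel and cokernel are zero or have dimension at least $\chi(1)/C$. The same argument, applied to the cone in Proposition \ref{average}, gives (c).

For (d), we may assume that $K$ is simple, by Theorem \ref{qst}(c). By \cite{Del80}, the eigenvalues of $F$ on $H^j(K,\chi)$ have absolute value at most $Q^{j/2}$. Now use Lemma \ref{asai}, part (a), and part (b) for all $j\ge i$.
\end{proof}

\begin{corollary}
Let $g\in\Gamma$ have a geometric conjugacy class of dimension $e$. For almost all $\chi$, we have $|\chi(g)|\le C\chi(1)Q^{-e/2}$. The constants do not depend on $g$.
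\end{corollary}

\begin{proof}
Work over $\F_Q$. Let $M$ be the direct image with compact supports of $\qlb$ under $x\mapsto xgx^{-1}$. Its complexity is bounded independently of $g$, and $\widehat M(\chi)=|\Gamma|\chi(g)/\chi(1)$. It has weights $\le0$ and lies in ${}^pD^{\le 2d-e}$. So its perverse constituents have weights at most $2d-e$, and Theorem \ref{vanishing}(d) gives $\widehat M(\chi)=O(Q^{d-e/2})$ for almost all $\chi$.
\end{proof}

\subsection{Negligible complexes}

\begin{definition}
For $K\in\dgg$, put $\nu_n(K)=b(G,L^*K)/|\Gamma|$. We say that $K$ is \emph{negligible} if $\nu_n(K)\to0$ as $n\to\infty$.
\end{definition}

For example, $\nu_n(\delta)=1$, so $\delta$ is not negligible.

\begin{prop}\label{negligible}
Let $K,K'\in\dgg$.
\begin{itemize}
\item[(a)] $\nu_n(K)=\sum_A\nu_n(A)+O(1/Q)$, where $A$ runs with multiplicity over the composition factors of all the $\pH^j(K)$.
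\item[(b)] $\nu_n(\iota^*K)=\nu_n(K)$ and $\nu_n(\DD K)=\nu_n(K)+O(1/Q)$. Also $\nu_n(K*K')\le C\min(\nu_n(K),\nu_n(K'))$.
\item[(c)] If $K$ and $K'$ are perverse, then $K*K'\in{}^pD^{\ge0}$, and we have $\nu_n({}^p\tau_{\ge1}(K*K'))=O(1/Q)$.
\item[(d)] The cone $\mathcal C$ of $K*K'\to K\star K'$ satisfies $\nu_n(\mathcal C)=O(1/Q)$.
\item[(e)] If $K$ is negligible, then $\nu_n(K)=O(1/Q)$. If $K$ is also defined over $\F_q$, then $\widehat K(\chi)=0$ for almost all $\chi$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Proposition \ref{average} and the perverse spectral sequence give
\begin{equation}\label{degreewise}
h^j_c(G,L^*K)=h^0_c(G,L^*\,\pH^jK)+O(Q^{d-1}).
\end{equation}
They also show that $h^0_c(G,L^*(-))$ is additive on exact sequences of perverse sheaves, up to the same error.

(b) The first statement is Lemma \ref{module}(b) with $V=W=\Reg$. The second follows from duality and Proposition \ref{average}. The third follows from Lemma \ref{module}(a), Proposition \ref{uniform} and the braiding.

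(c) Multiplication is affine, so $K*K'\in{}^pD^{\ge0}$. Consider the terms $H^j(K',H^i(K,\Reg))$ of Lemma \ref{module}(a). If $i>0$, the dimension is $O(Q^{d-1})$ by Propositions \ref{average} and \ref{uniform}. If $j>0$, the same holds by Lemma \ref{ratio} and Proposition \ref{average}. Now use \eqref{degreewise}.

(d) Put $\EE=\EE_{\Reg}$. The map $K*K'*\EE\to K\star K'\star\EE$ factors in two ways:
\begin{gather*}
(K*K')*\EE\longrightarrow(K\star K')*\EE\longrightarrow(K\star K')\star\EE,\\
K*(K'*\EE)\longrightarrow K\star(K'*\EE)\longrightarrow K\star(K'\star\EE).
\end{gather*}
All terms are equivariant for twisted conjugation. Their cohomology sheaves are therefore local systems, and their stalks can be computed on the fibres of multiplication. Call an arrow \emph{small} if its cone has total rank $O(Q^{d-1})$.

The upper right arrow is small by Proposition \ref{average}. So is the lower left arrow, since the cohomology sheaves of $K'*\EE$ are summands of $O(1)$ copies of $\EE$, by Lemma \ref{ratio}. The arrow $K'*\EE\to K'\star\EE$ is small. Hence the lower right arrow is small, by the dual of Proposition \ref{uniform}. It follows that the upper left arrow is small. The rank of its cone is $|\Gamma|\,\nu_n(\iota^*\mathcal C)$.

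(e) By (a), we may assume that $K=A$ is simple and perverse. Under \eqref{adj}, the identity of $A$ corresponds to a map $A*A^\vee\to\delta$. By (a) and (b), $\pH^0(A*A^\vee)$ is negligible. It has no nonzero map to $\delta$, which is simple and not negligible. So our map factors through $M={}^p\tau_{\ge1}(A*A^\vee)$. By \eqref{adj} again, the identity of $A$ factors through $M\star A=\DD(\DD M*\DD A)$. Parts (b) and (c) give
$$\nu_n(A)\le\nu_n(M\star A)=O(1/Q).$$
By Lemma \ref{ratio}, $H^*(A,\chi)=0$ for almost all $\chi$. Lemma \ref{asai} gives the last assertion.
\end{proof}

By (a), the negligible complexes form a thick subcategory. They are the complexes whose perverse cohomology lies in the Serre subcategory of negligible perverse sheaves. The perverse $t$-structure therefore descends to the Verdier quotient, and its heart is the Serre quotient \cite[\S3.6]{GL}. Call this heart $\overline{\mathscr P}(G)$.

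\begin{theorem}\label{category}
The convolutions $*$ and $\star$ induce the same exact tensor product $\otimes$ on $\overline{\mathscr P}(G)$. This makes $\overline{\mathscr P}(G)$ a rigid braided abelian category, with simple unit $\delta$ and duality $K\mapsto K^\vee$. Over $\F_q$, the images of the perverse sheaves that are pure of weight $0$ form a rigid abelian tensor subcategory $\TT(G)$.
\end{theorem}

\begin{proof}
By Proposition \ref{negligible}(b), both convolutions and duality descend to the Verdier quotient. Hence so do the braiding, the twist and the adjunction \eqref{adj}. There $*$ is $t$-exact by (c), and it agrees with $\star$ by (d). Thus the canonical map from $Y*K^\vee$ to the internal Hom from $K$ to $Y$ is an isomorphism for all $Y$. This says that $K^\vee$ is a dual of $K$.

If $K$ and $K'$ are pure of weight $0$, let $K\circ K'$ be the image of the map $\pH^0(K*K')\to\pH^0(K\star K')$. The source has weights $\le0$ and the target has weights $\ge0$. So $K\circ K'$ is pure of weight $0$, and it represents $K\otimes K'$. Purity of weight $0$ is also preserved by duals and subquotients.
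\end{proof}

\subsection{The distribution of Fourier coefficients}
Let $K$ be an equivariant perverse sheaf over $\F_q$, pure of weight $0$. Let $K_{a,b}$ be the pure sheaf representing $K^{\otimes a}\otimes(K^\vee)^{\otimes b}$ obtained by iterating $\circ$. Put $W_{a,b}=\Hom(\delta,K_{a,b})$, computed over $k$. Let $\mu_{K,n}$ be the image of $\Pl$ under $\widehat K$.

\begin{theorem}\label{law}
There are sets $X_n$ of characters, of measure $1-O(1/Q)$, on which $|\widehat K|\le C$, such that
\begin{equation}\label{moments}
\int_{X_n}\widehat K^{\,a}\,\overline{\widehat K}{}^{\,b}\,d\!\Pl=\Tr(F\mid W_{a,b})+O_{a,b}(Q^{-1/2}).
\end{equation}
The averages $\frac1R\sum_{n\le R}\mu_{K,n}$ converge weakly to a compactly supported probability measure $\mu_K$. The moment $\int z^a\bar z^b\,d\mu_K$ is the multiplicity of $\delta$ as a composition factor of $K^{\otimes a}\otimes(K^\vee)^{\otimes b}$ in $\TT(G)$. If Frobenius acts unipotently on every $W_{a,b}$, then $\mu_{K,n}$ itself converges to $\mu_K$.
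\end{theorem}

\begin{proof}
Theorem \ref{vanishing}(d) provides $X_n$. Put $M=K_{a,b}$. By Proposition \ref{negligible}(e), the integrand in \eqref{moments} equals $\widehat M$ for almost all $\chi$. Apply Theorem \ref{vanishing}(d) to $M$, for $1\le i\le d+1$. It shows that the integral of $|\widehat M|$ over any set of measure $O(1/Q)$ is
$$O\Bigl(Q^{-1}+\sum_{i=1}^{d}Q^{i/2}Q^{-i}\Bigr)=O(Q^{-1/2}).$$
So, up to this error, the left side of \eqref{moments} equals $\int\widehat M\,d\!\Pl$. By Fourier inversion this is $t_M(1)$.

Pure perverse sheaves are geometrically semisimple. Hence $M$ is the sum of $\delta\otimes W_{a,b}$ and a pure perverse sheaf whose stalk at $1$ lies in negative degrees. The latter stalk has bounded dimension and weights $\le-1$. Thus $t_M(1)=\Tr(F\mid W_{a,b})+O(Q^{-1/2})$, which proves \eqref{moments}.

The eigenvalues of the $q$-Frobenius on $W_{a,b}$ have absolute value $1$. The average over $n$ of $\Tr(F\mid W_{a,b})$ therefore tends to the multiplicity of the eigenvalue $1$. This is the multiplicity of $\delta$ in $M$. After restriction to $X_n$, all the measures are supported in one disc, so convergence of moments implies weak convergence. The last assertion follows in the same way.
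\end{proof}

\begin{remark}
The error in \eqref{moments} does not depend on $p$. Hence equidistribution also holds for sheaves of bounded complexity over fields of varying characteristic, whenever the main terms stabilize.
\end{remark}

\subsection{Easy groups}
It remains to decide when $\mu_K$ comes from a group. The obstruction to symmetry in $\TT(G)$ is the twist, and easiness removes it.

\begin{lemma}\label{symmetric}
If $G$ is easy, then the braiding on $\TT(G)$ is symmetric.
\end{lemma}

\begin{proof}
Since $g\in Z(g)^\circ$, the element $g$ acts trivially on the cohomology of every stalk at $g$. So $\theta=1$ on simple perverse sheaves over $k$, and hence on pure ones. By naturality, $\theta=1$ on all of $\TT(G)$. Now \eqref{balance} gives $\beta_{K',K}\beta_{K,K'}=1$.
\end{proof}

For easy $G$, an object $K\in\TT(G)$ thus has exterior powers $\Lambda^mK$. It also has Adams operations $\psi^mK$ in the complexified Grothendieck ring. They are given by $\psi^mK=\sum_\xi\xi\,[(K^{\otimes m})_\xi]$, the sum over the eigenobjects of an $m$-cycle. They satisfy Newton's identity
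\begin{equation}\label{newton}
\sum_{m\ge0}(-z)^m[\Lambda^mK]=\exp\Bigl(-\sum_{m\ge1}\psi^mK\,\frac{z^m}{m}\Bigr).
\end{equation}
By Proposition \ref{negligible}(e), $K\mapsto\widehat K$ is a ring homomorphism on the Grothendieck ring, provided that we identify functions agreeing for almost all $\chi$.

\begin{lemma}\label{adams}
Let $G$ be easy and $K\in\TT(G)$. For each $m\ge1$ and almost all $\chi$,
$$\chi(1)\,\widehat{\psi^mK}(\chi)=\Tr(F^m\mid H^*(\iota^*K,\chi^*)).$$
\end{lemma}

\begin{proof}
The $m$-cycle is represented by the automorphism $\sigma=\beta_{K,K^{*(m-1)}}$ of $K^{*m}$. We may equally use its inverse. Decomposing into generalized eigenobjects shows that, for almost all $\chi$,
$$\chi(1)\,\widehat{\psi^mK}(\chi)=\sum_{g\in\Gamma}\Tr(\sigma^{\pm1}F\mid(K^{*m})_g)\,\chi(g).$$
On the variety $a_1\cdots a_m=g$, the map $\sigma$ is induced by
$$s(a_1,\dots,a_m)=(a_2,\dots,a_m,g^{-1}a_1g).$$
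This automorphism has finite order and commutes with $F$. With the appropriate sign, the trace formula expresses the trace above as a sum over the points where $F=s$. These points correspond to the elements $a=a_1$ satisfying
$$g=aF(a)\cdots F^{m-1}(a),\qquad F^m(a)=g^{-1}ag.$$
Conversely, these two equations imply $F(g)=g$.

The local term is the trace on $K_a$ of $F^m$ composed with transport by $a_2\cdots a_m=a^{-1}g$. As $a$ acts trivially on the cohomology of $K_a$, we may transport by $g$ instead.

Write $a=x^{-1}F(x)$, so that $g=x^{-1}F^m(x)$, and put $a'=xax^{-1}=F(x)x^{-1}$. The second equation above says that $a'\in G^{F^m}$. Transport by $x$ identifies the local term with $t_{K,m}(a')$. Applying \eqref{langtrace} with $y=x^{-1}$ gives $\chi(g)=t_{\EE_{\chi^*},m}(a'^{-1})$. Both $x\mapsto a$ and $x\mapsto a'$ are $|\Gamma|$-to-one. So the whole sum equals
$$\sum_{a'\in G^{F^m}}t_{K,m}(a')\,t_{\EE_{\chi^*},m}(a'^{-1}),$$
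and the trace formula completes the proof.
\end{proof}

\begin{theorem}\label{easy}
If $G$ is easy, then $\TT(G)$ is Tannakian. For every $K\in\TT(G)$, there are a compact Lie group $\mathsf K$ and a representation $\rho$ of $\mathsf K$ such that $\mu_K$ is the image of Haar measure under $\Tr\rho$.
\end{theorem}

\begin{proof}
By Theorem \ref{vanishing}, for almost all $\chi$ the space $H^*(\iota^*K,\chi^*)$ lies in degree $0$ and has dimension at most $C\chi(1)$. The eigenvalues of $F$ on it have absolute value at most $1$. Hence
$$\det\bigl(1-zF\mid H^0(\iota^*K,\chi^*)\bigr)^{1/\chi(1)}$$
is holomorphic and bounded by $2^C$ on the open unit disc.

Fix $m_0$. By \eqref{newton} and Lemma \ref{adams}, for almost all $\chi$ the Taylor coefficients of this function in degrees $m\le m_0$ are $(-1)^m\widehat{\Lambda^mK}(\chi)$. Parseval's identity gives
$$\sum_{m\le m_0}|\widehat{\Lambda^mK}(\chi)|^2\le4^C,\qquad\text{and so}\qquad\sum_{m\le m_0}\int|z|^2\,d\mu_{\Lambda^mK}\le4^C.$$
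Here $C$ does not depend on $m_0$.

If $M\in\TT(G)$ is nonzero, then the evaluation map $M\otimes M^\vee\to\delta$ is nonzero. Theorem \ref{law} then gives $\int|z|^2d\mu_M\ge1$. Therefore $\Lambda^mK=0$ for some $m$. Deligne proved that a rigid symmetric abelian tensor category in characteristic zero, in which the unit has only scalar endomorphisms and every object is killed by some exterior power, is Tannakian \cite[Th\'eor\`eme 7.1]{Del90}. So $\TT(G)$ is Tannakian.

Replacing $K$ by its semisimplification does not change $\mu_K$. The subcategory generated by $K$ is then the category of representations of a complex algebraic group with a faithful semisimple representation $\rho$, corresponding to $K$. This group is reductive, and we take $\mathsf K$ to be a maximal compact subgroup. The multiplicity of the unit in $\rho^{\otimes a}\otimes(\rho^*)^{\otimes b}$ is $\int_{\mathsf K}(\Tr\rho)^a(\overline{\Tr\rho})^b$. By Theorem \ref{law}, the two compactly supported measures have the same moments, so they are equal.
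\end{proof}

Combining Theorem \ref{easy} with the main theorem of \cite{Lip} and the examples of Section 1 gives the following:

\begin{corollary}
The Fourier coefficients of equivariant perverse sheaves that are pure of weight $0$ obey the Sato--Tate law of a compact Lie group in each of these cases:
\begin{itemize}
\item[(1)] $G$ is a unipotent group with trivial $\mathbb{L}$-packets, for instance $\mathrm{UL}_N$;
\item[(2)] $G$ is the unit group of a finite-dimensional algebra, for instance $\mathrm{GL}_N$ or $\mathrm{GL}_N(k[\epsilon]/\epsilon^r)$.
\end{itemize}
\end{corollary}

\end{document}
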